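\documentclass[letterpaper,12pt]{amsart}
\usepackage{amssymb,amsfonts,fullpage,enumitem,hyperref}
\setlist[enumerate,1]{label={(\alph*)}}

\newtheorem{tm}{Theorem}[section]
\newtheorem{pr}[tm]{Proposition}
\newtheorem{lm}[tm]{Lemma}
\newtheorem{cy}[tm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[tm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[tm]{Remark}
\newtheorem{ex}[tm]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathcal M}
\newcommand{\X}{\mathcal X}
\newcommand{\Nov}{\mathcal N}
\newcommand{\m}{\mathfrak m}
\newcommand{\f}{\mathfrak f}
\newcommand{\el}{\mathfrak l}
\newcommand{\hb}{\mathfrak b}
\newcommand{\hL}{\widehat L}
\newcommand{\ho}{\widehat\omega}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\PD}{PD}

\begin{document}
\title{Degenerations, obstructions and formality}
\author{Claude}
\date{Autonomous unpublished manuscript}

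\begin{abstract}
Solomon showed that the Fukaya $A_\infty$ algebra of a Maslov zero Lagrangian torus is quasi-isomorphic to its de Rham cohomology over the Novikov field, provided an anti-symplectic involution acts on the torus by inversion. We prove the same conclusion, with no symmetry at all, for the tori that collapse to a zero dimensional stratum of a K\"ahler degeneration. These include the special Lagrangian SYZ fibers in the generic region of every polarized maximal degeneration of Calabi-Yau manifolds. We also extend the general form of Solomon's theorem to anti-symplectic diffeomorphisms of any order that satisfy an eigenvalue condition. Some hypothesis is needed: in each dimension $n \geq 3$ we find obstructed special Lagrangian tori in a projective Calabi-Yau manifold.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Main result}
Let $(X,\omega)$ be a closed symplectic manifold. Lagrangian submanifolds are closed, connected, oriented and equipped with a $Pin$ structure. We write $\Nov$ for the Novikov field over $\C,$ with formal variable $T,$ and $\Nov_+$ for the series with only positive exponents. Algebras over $\Nov$ are graded modulo the minimal Maslov number. We say $H^*(L) = H^*(L;\C)$ is \textbf{free} if it is the free graded commutative algebra $\Lambda V$ on a vector space $V$ concentrated in odd degree.

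Suppose $H^*(L)$ is free, the Maslov class of $L$ vanishes modulo $4,$ and an anti-symplectic involution preserves $L$ and its $Pin$ structure and acts on $H^*(L)$ through $-\Id_V.$ Solomon~\cite[Theorem 1.2]{Sol} proved that the Fukaya $A_\infty$ algebra of $L$ is then quasi-isomorphic to $H^*(L)\otimes\Nov.$ We prove this for two classes of Lagrangians. The first contains Solomon's.

\begin{df}\label{df:was}
Let $\phi$ be a diffeomorphism of $X$ with $\phi^*\omega = -\omega.$ A Lagrangian submanifold $L$ is \textbf{weakly $\phi$ anti-symmetric} if
\begin{itemize}
\item $\phi$ preserves $L$ and its $Pin$ structure.
\item The Maslov class of $L$ is divisible by $4.$
\item The subgroup of $\C^*$ generated by the eigenvalues of $g = (-1)^{\deg}\phi^*$ on $H^*(L)$ does not contain $-1.$
\end{itemize}
\end{df}
Solomon's case is $\phi^2 = \Id$ and $g = \Id.$ Here $\phi$ may have any order, and $g$ may, for example, be unipotent, have odd order, or have positive eigenvalues.

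The second class involves no symmetry. A \textbf{degeneration} is a proper holomorphic map $f : \X \to \Delta$ from a K\"ahler manifold of dimension $n+1\geq 2$ to a disk, which is a submersion over $\Delta\setminus\{0\}.$ Write $X_t = f^{-1}(t).$ A \textbf{corner} is a point $p \in X_0$ with holomorphic coordinates centered at $p$ such that
\[
f = z_0z_1\cdots z_n
\]
and the hyperplanes $\{z_i = 0\}$ belong to distinct irreducible components $Y_0,\ldots,Y_n$ of $X_0.$ Nothing is assumed about the singularities of $X_0$ elsewhere. For $r \in \R_{>0}^{n+1}$ and $|t| = r_0\cdots r_n,$ set
\[
\hL_r = \{|z_i| = r_i,\ i = 0,\ldots,n\} \subset \X, \qquad L_{r,t} = \hL_r \cap X_t.
\]
We call $r$ \textbf{small} if $|r|$ is less than a constant that depends only on the corner and is fixed in Section~\ref{ssec:kf}.

\begin{df}\label{df:vt}
Let $\omega$ be a symplectic form on $X_t$ whose cohomology class extends to $\X.$ A Lagrangian submanifold $L \subset (X_t,\omega)$ is a \textbf{vanishing torus} if $L = \psi(L_{r,t})$ for a corner, a small $r,$ and a diffeomorphism $\psi$ isotopic to the identity such that $\psi^*\omega$ tames the complex structure of $X_t.$
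\end{df}
Every corner gives rise to vanishing tori. See Remark~\ref{rem:exist}.

\begin{tm}\label{tm:main}
Suppose $L$ is Lagrangian isotopic to one of the following:
\begin{enumerate}
\item\label{it:sym} a weakly anti-symmetric Lagrangian submanifold with free cohomology;
\item\label{it:van} a vanishing torus whose minimal Maslov number is not $2.$
\end{enumerate}
Then the Fukaya $A_\infty$ algebra of $L$ is quasi-isomorphic to the graded commutative algebra $H^*(L)\otimes\Nov.$
\end{tm}
The isotopy need not be Hamiltonian. As in~\cite[Corollary 1.3]{Sol}, it follows that $L$ is unobstructed, formal and non-displaceable, that its moduli space of bounding cochains is $H^1(L)\otimes\Nov_+,$ and that its Floer cohomology ring is $H^*(L)\otimes\Nov$ for each bounding cochain. Much of this survives when the cohomology ring is arbitrary.

\begin{tm}\label{tm:nonfree}
Suppose $L$ is Lagrangian isotopic to a weakly anti-symmetric Lagrangian submanifold. Then $L$ is unobstructed and non-displaceable. For every bounding cochain $b,$ the ring $HF^*(L,b)$ is graded commutative and is isomorphic to $H^*(L)\otimes\Nov$ as a graded vector space.
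\end{tm}

\begin{ex}
The diagonal in $S^2\times\overline{S^2}$ is weakly anti-symmetric for the exchange of factors, and its Floer cohomology is the semisimple ring $QH^*(S^2).$ So, freeness cannot be dropped from Theorem~\ref{tm:main}\ref{it:sym}. A small round circle in $S^2$ is displaceable. It is reversed by a reflection, and it is Lagrangian isotopic to a vanishing torus of a degeneration of conics. So, the Maslov hypothesis cannot be dropped from either part.
\end{ex}

\subsection{Mirror symmetry}
In the proposal of Strominger, Yau and Zaslow~\cite{SYZ}, a Calabi-Yau manifold near a maximal degeneration is fibered by special Lagrangian tori, which correspond to the points of the mirror. For this to hold, the Fukaya $A_\infty$ algebra of a fiber must be an exterior algebra. For degenerations, Solomon's theorem gives this when a real structure supplies the involution~\cite[Example 1.8]{Sol}.

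The tori are now known to exist in general. Given a polarized maximal degeneration of compact Calabi-Yau manifolds and $\delta > 0,$ the work of Li~\cite{Li23,Li26} and Blum-Liu~\cite{BL} produces, for all small $t,$ a special Lagrangian torus fibration on an open subset of $X_t$ of normalized measure at least $1-\delta.$ We call its fibers the \textbf{SYZ fibers}.

\begin{cy}\label{cy:syz}
For every polarized maximal degeneration of compact Calabi-Yau manifolds, every $\delta>0,$ and all sufficiently small $t,$ the SYZ fibers are Maslov zero vanishing tori. Thus, if $L$ is an SYZ fiber or is Lagrangian isotopic to one, its Fukaya $A_\infty$ algebra is quasi-isomorphic to $\Lambda H^1(L)\otimes\Nov.$
\end{cy}

One might hope to remove all remaining hypotheses and prove the same for every Maslov zero torus, or at least every special Lagrangian torus, in a compact Calabi-Yau manifold. In complex dimension at most $2,$ such a torus bounds no non-constant holomorphic disks for a generic almost complex structure. In every higher dimension, the statement is false.

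\begin{tm}\label{tm:counter}
For each $n \geq 3,$ there is a projective $n$-fold $X$ with trivial canonical bundle, a Ricci-flat K\"ahler form, and a special Lagrangian torus $L \subset X$ with the following properties for every $Pin$ structure.
\begin{enumerate}
\item\label{it:nf} $L$ is fixed pointwise by an anti-symplectic involution, and its Fukaya $A_\infty$ algebra is not quasi-isomorphic to $H^*(L)\otimes\Nov.$
\item\label{it:ob} Arbitrarily close to $L$ there are special Lagrangian tori that admit no bounding cochain.
\end{enumerate}
For $n = 3,$ one can take $X$ to be a simply connected Schoen threefold.
\end{tm}
In particular, the eigenvalue condition cannot be dropped from Definition~\ref{df:was}. We do not settle whether the smooth fibers of an arbitrary singular Lagrangian fibration, unrelated to a degeneration, are unobstructed.

\subsection{Context}
Besides~\cite{Sol}, the closest earlier results are the following. Shelukhin, Tonkonog and Vianna~\cite{STV} prove unobstructedness of the smooth fibers for a class of Lagrangian fibrations of the whole of $X$ with prescribed singularities. Yuan~\cite{Yu24} proves that a strong form of unobstructedness propagates through connected families of graded Lagrangians, and notes that Solomon's theorem supplies a starting point. He records the unobstructedness of SYZ fibers as a folklore expectation; it is an input to the family Floer construction of the mirror~\cite{Yu20}. Theorem~\ref{tm:main}\ref{it:van} requires no global fibration, no real structure, and no torus already known to be unobstructed. A related closed string problem is the commutativity of the fixed point Floer cohomology ring of the monodromy. Bai and Haney~\cite{BH} prove it for a class of real toric degenerations using the involution, and announce work with Krutowski on the general case. Lagrangians fixed pointwise by an involution, as in Theorem~\ref{tm:counter}\ref{it:nf}, are studied in~\cite{FO17}.

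Several of our tools are borrowed. The obstruction theory in Hochschild cohomology and the sign of conjugation come from~\cite{Sol}. The lowest energy at which a symmetrized operation is non-zero is the basic invariant of~\cite{STV}. Invariance under Lagrangian isotopy uses Fukaya's trick~\cite{Fu10}, and for Maslov zero tori it is essentially Yuan's theorem. The view of the $A_\infty$ relations as a master equation for the disk counts appears in~\cite{Fu06,Aur}. Holomorphic sections with boundary on a family of tori over a circle are counted, for another purpose, in~\cite{GI}.

\subsection{Outline}
Section~\ref{sec:alg} studies $A_\infty$ algebras whose symmetrized operations all vanish, which we call abelian, and proves a criterion for this property. Section~\ref{sec:Fuk} lists the facts about Fukaya $A_\infty$ algebras that we use and reduces Theorems~\ref{tm:main} and~\ref{tm:nonfree} to showing that $L$ is abelian. Section~\ref{sec:sym} does this for weakly anti-symmetric Lagrangians.

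Section~\ref{sec:van} treats vanishing tori. The idea is to study the torus $\hL_r$ in the total space. The disks that lie in a fiber of $f$ define an $A_\infty$ algebra that maps onto the algebra of $L_{r,t}.$ In addition, $\hL_r$ bounds $n+1$ families of small coordinate disks, which are distinguished by their intersection numbers with the divisors $Y_i.$ Each family therefore gives a separate $A_\infty$ relation, which says that the first obstruction is annihilated by contraction with its boundary class. These classes span $H_1(\hL_r),$ so the obstruction vanishes.

Section~\ref{sec:counter} proves Theorem~\ref{tm:counter}. Appendix~\ref{sec:syz} deduces Corollary~\ref{cy:syz}.

\section{Algebraic preliminaries}\label{sec:alg}
We follow the sign conventions of~\cite[Section 2]{Sol}, but keep track of more than the energy of a disk.

\subsection{Labeled algebras}
Let $\Pi$ be an abelian group with homomorphisms $\omega : \Pi \to \R$ and $\mu : \Pi \to 2\Z.$ A submonoid $G \subset \Pi$ is \textbf{discrete} if $\omega > 0$ on $G\setminus\{0\}$ and each set $\{\beta \in G \mid \omega(\beta) \leq E\}$ is finite. A non-zero element of $G$ is \textbf{indecomposable} if it is not the sum of two non-zero elements of $G.$ A \textbf{face} is a submonoid $G_0\subset G$ such that $\beta_1,\beta_2 \in G$ and $\beta_1+\beta_2 \in G_0$ imply $\beta_1,\beta_2 \in G_0.$

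A \textbf{$\Pi$ labeled $A_\infty$ algebra} is a $\Z$ graded complex vector space $C$ with operations $\m_{k,\beta} : C^{\otimes k} \to C$ of degree $2-k-\mu(\beta),$ for $k \geq 0$ and $\beta$ in a discrete monoid, such that $\m_{0,0} = 0$ and
\begin{equation}\label{eq:ainf}
\sum_{\substack{k_1+k_2 = k+1,\ 1 \leq i \leq k_1\\ \beta_1+\beta_2 = \beta}} (-1)^{*}\,\m_{k_1,\beta_1}(\alpha_1,\ldots,\alpha_{i-1},\m_{k_2,\beta_2}(\alpha_i,\ldots),\ldots,\alpha_k) = 0.
\end{equation}
Here $* = \sum_{j<i}(|\alpha_j|+1).$ The algebra is \textbf{weakly minimal} if $\m_{1,0} = 0.$ A \textbf{homomorphism} $(C,\m) \to (C',\m')$ is a collection of maps $\f_{k,\beta}:C^{\otimes k}\to C'$ of degree $1-k-\mu(\beta),$ supported in a discrete monoid, such that $\f_{0,0} = 0$ and
\begin{multline}\label{eq:hom}
\sum_{\substack{r_1+\cdots+r_l = k\\ \beta_0+\cdots+\beta_l = \beta}} \m'_{l,\beta_0}(\f_{r_1,\beta_1}(\alpha_1,\ldots),\ldots,\f_{r_l,\beta_l}(\ldots,\alpha_k)) = \\
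= \sum_{\substack{k_1+k_2 = k+1,\ 1 \leq i \leq k_1\\ \beta_1+\beta_2 = \beta}} (-1)^{*}\,\f_{k_1,\beta_1}(\alpha_1,\ldots,\alpha_{i-1},\m_{k_2,\beta_2}(\alpha_i,\ldots),\ldots,\alpha_k).
\end{multline}
Its \textbf{linear term} is $\f_{1,0}.$ A \textbf{formal diffeomorphism} of $C$ is a collection of maps $\f_{k,\beta}:C^{\otimes k}\to C$ with the same degree and support conditions, with $\f_{1,0}$ invertible and all $\f_{0,\beta} = 0.$ There is then a unique structure $\f^*\m$ for which $\f : (C,\f^*\m) \to (C,\m)$ is a homomorphism.

Moduli spaces are perturbed only finitely many at a time, so the following notion is convenient. An \textbf{approximate homomorphism} with linear term $h$ is a sequence of collections $\f^N$ as above, supported in a common discrete monoid and with $\f^N_{1,0} = h,$ such that for each $(k,\beta)$ equation~\eqref{eq:hom} holds when $N$ is large. Approximate homomorphisms can be composed, because each equation for a composite follows from finitely many equations for the factors.

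The following three constructions apply to algebras, homomorphisms and approximate homomorphisms alike. One can \textbf{push forward} the labels along a homomorphism $\Pi \to \Pi'$ compatible with $\omega$ and $\mu,$ by summing over its fibers. One can \textbf{restrict} to a face $G_0$ of the supporting monoid, by discarding the other labels. One can pass to the \textbf{opposite},
\[
\m^{op}_{k,\beta}(\alpha_1,\ldots,\alpha_k) = (-1)^{s_\tau(\alpha)+k+1}\m_{k,\beta}(\alpha_k,\ldots,\alpha_1).
\]
Here $(-1)^{s_\sigma(\alpha)}$ is the Koszul sign of a permutation $\sigma$ for the degrees $|\alpha_j|+1,$ and $\tau$ is the order reversing permutation. Finally, the operations $\m_k = \sum_\beta T^{\omega(\beta)}\m_{k,\beta}$ make $C\otimes\Nov$ a gapped $A_\infty$ algebra in the sense of~\cite{Sol}.

\subsection{Symmetrization}
For a map $\eta$ defined on $C^{\otimes k},$ set
\[
\widehat\eta(\alpha_1,\ldots,\alpha_k) = \sum_{\sigma \in S_k}(-1)^{s_\sigma(\alpha)}\eta(\alpha_{\sigma(1)},\ldots,\alpha_{\sigma(k)}).
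\]
For a weakly minimal algebra, write $\el_{k,\beta} = \widehat\m_{k,\beta}$ and
\[
\nu(\m) = \min\{(\omega(\beta),k) \mid \el_{k,\beta} \neq 0\},
\]
where pairs are ordered lexicographically. We call $\m$ \textbf{abelian}, and write $\nu(\m) = \infty,$ if all $\el_{k,\beta}$ vanish. This property is preserved by push-forward of labels.

\begin{lm}\label{lm:lead}
Suppose there is an approximate homomorphism $(C,\m) \to (C',\m')$ of weakly minimal algebras with linear term $h.$ If $(\omega(\beta),k) \leq \min(\nu(\m),\nu(\m')),$ then
\[
\el'_{k,\beta}\circ h^{\otimes k} = h\circ\el_{k,\beta}.
\]
\end{lm}
\begin{proof}
Take $\f = \f^N$ satisfying~\eqref{eq:hom} for $(k,\beta).$ Symmetrizing gives
\[
\sum \pm\frac{1}{l!}\,\el'_{l,\beta_0}\bigl(\widehat\f_{|I_1|,\beta_1}(\alpha_{I_1}),\ldots,\widehat\f_{|I_l|,\beta_l}(\alpha_{I_l})\bigr) = \sum \pm\,\widehat\f_{|I_1|+1,\beta_1}\bigl(\el_{|I_2|,\beta_2}(\alpha_{I_2}),\alpha_{I_1}\bigr).
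\]
The sums run over decompositions of $\beta$ and ordered partitions of $\{1,\ldots,k\}$ into possibly empty sets, and the signs are Koszul signs. On the right, a non-zero term has $\beta_2 = \beta$ and $|I_2| = k.$ So, the right side is $h\circ\el_{k,\beta}.$ On the left, a non-zero term has $\beta_0 = \beta$ and $l \geq k.$ The other labels are then zero, and $\f_{0,0} = 0$ forces $l = k$ and $|I_j| = 1.$ So, the left side is $\el'_{k,\beta}\circ h^{\otimes k}.$
\end{proof}

\begin{cy}\label{cy:nu}
If $h$ is surjective, then $\nu(\m') \geq \nu(\m).$ If $h$ is invertible, then $\nu(\m') = \nu(\m).$
\end{cy}
\begin{proof}
If the two values differ, apply Lemma~\ref{lm:lead} at the smaller one.
\end{proof}

\begin{lm}\label{lm:bc}
If $\m$ is abelian, then every $b \in C\otimes\Nov_+$ of degree $1$ is a bounding cochain, $\m_1^b = 0,$ and the product defined by $\m_2^b$ is graded commutative.
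\end{lm}
\begin{proof}
The symmetrization of the deformed operation $\m^b_j$ is
\[
\sum_{k,\beta}\frac{T^{\omega(\beta)}}{k!}\,\el_{j+k,\beta}(\alpha_1,\ldots,\alpha_j,b^{\otimes k}) = 0.
\]
Take $j = 0,1,2.$
\end{proof}

\subsection{Deformations of free algebras}
Let $A = \Lambda V$ with $V$ finite dimensional and concentrated in odd degree. A \textbf{deformation} of $A$ is a labeled structure on $A$ with $\m_{2,0}(\alpha_1,\alpha_2) = (-1)^{|\alpha_1|}\alpha_1\alpha_2$ and $\m_{k,0} = 0$ for $k \neq 2.$ Graded commutativity gives $\el_{k,0} = 0$ for all $k.$

Let $\hb$ denote the Hochschild differential of $A.$ We use three standard facts about a cocycle $\eta : A[1]^{\otimes k} \to A.$
\begin{enumerate}[label=(H\arabic*)]
\item\label{H1} If $\widehat\eta$ vanishes on $V^{\otimes k},$ then $\eta$ is exact.
\item\label{H2} If $\eta$ is exact, then $\widehat\eta = 0.$
\item\label{H3} $\widehat\eta$ vanishes whenever one of its arguments is $1.$
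\end{enumerate}
Fact~\ref{H1} is the Hochschild-Kostant-Rosenberg theorem in the form~\cite[Theorem 7.4]{Sol}. Fact~\ref{H2} holds because the terms of a symmetrized coboundary cancel in pairs by graded commutativity. Fact~\ref{H3} follows from~\ref{H2}, since each cocycle is cohomologous to a normalized one.

\begin{pr}\label{pr:nf}
Let $\m$ be a deformation of $A$ supported in $G,$ and let $E \in (0,\infty]$ be the first entry of $\nu(\m).$ There is a formal diffeomorphism $\f$ supported in $G,$ whose label $0$ part is the identity, such that $\m' = \f^*\m$ satisfies
\[
\m'_{k,\beta} = 0, \qquad 0 < \omega(\beta) < E.
\]
If $E < \infty,$ the operations $\el'_{k,\beta}$ with $\omega(\beta) = E$ have the following properties.
\begin{enumerate}
\item\label{it:unit} They vanish whenever an argument is $1.$
\item\label{it:gen} At least one of them is non-zero on $V^{\otimes k}.$
\end{enumerate}
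\end{pr}
\begin{proof}
Let $e$ be a positive value of $\omega$ on $G,$ and suppose $\m_{k,\beta} = 0$ for $0 < \omega(\beta) < e.$ For $\omega(\beta) = e,$ equation~\eqref{eq:ainf} says that $\hb(\m_{k,\beta}) = 0.$ Suppose further that
\begin{equation}\label{eq:star}
\el_{k,\beta}|_{V^{\otimes k}} = 0 \quad\text{for all $k$ and all $\beta$ with $\omega(\beta) = e.$}
\end{equation}
By~\ref{H1}, these cocycles are exact. By~\ref{H2}, those with $k \leq 1$ vanish. For $k \geq 2,$ choose homogeneous $\f_{k-1,\beta}$ with $\hb(\f_{k-1,\beta}) = -\m_{k,\beta}.$ Together with $\f_{1,0} = \Id,$ these maps form a formal diffeomorphism. By~\eqref{eq:hom}, pulling back by it changes nothing below energy $e,$ and at energy $e$ gives
\[
(\f^*\m)_{k,\beta} = \m_{k,\beta} + \hb(\f_{k-1,\beta}) = 0.
\]
By Corollary~\ref{cy:nu}, pulling back does not change $\nu.$ So,~\eqref{eq:star} holds at each stage with $e < E,$ and we can remove these energies in increasing order. If $E = \infty,$ the composition of the formal diffeomorphisms stabilizes in each label because $G$ is discrete.

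If $E < \infty,$ we reach $e = E$ after finitely many steps. Claim~\ref{it:unit} follows from~\ref{H3}. If~\ref{it:gen} failed, one more step would increase $\nu,$ which is impossible.
\end{proof}

\subsection{A vanishing criterion}
The following is the algebraic core of Theorem~\ref{tm:main}\ref{it:van}.

\begin{tm}\label{tm:crit}
Let $V$ be concentrated in degree $1.$ Let $\m$ be a deformation of $\Lambda V$ supported in $G,$ and let $G_0 \subset G$ be a face on which $\mu$ does not take the value $2.$ Suppose there are indecomposable elements $\lambda_0,\ldots,\lambda_n \in G\setminus G_0$ with $\mu(\lambda_i) = 2$ such that:
\begin{enumerate}
\item\label{it:span} The functionals $\m_{1,\lambda_i}|_V : V \to \Lambda^0V = \C$ span $V^*.$
\item\label{it:sep} If $\beta \in G_0$ and $\beta+\lambda_i = \beta'+\beta''$ with $\beta',\beta'' \in G,$ then either $\{\beta',\beta''\} = \{\beta,\lambda_i\},$ or one of $\beta',\beta''$ belongs to $G_0$ and has energy less than $\omega(\beta).$
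\end{enumerate}
Then the restriction of $\m$ to $G_0$ is abelian.
\end{tm}
\begin{proof}
Suppose not. Apply Proposition~\ref{pr:nf} to the restriction, obtaining $E < \infty$ and $\f$ supported in $G_0.$ Replace the whole structure $\m$ by $\f^*\m.$ The operations with label $\lambda_i$ do not change, since $\lambda_i$ is indecomposable and is not in $G_0.$ Choose $\beta \in G_0$ of energy $E,$ and then the least $k,$ such that $\el_{k,\beta}$ is non-zero on $V^{\otimes k}.$

Let $b \in V.$ Evaluate~\eqref{eq:ainf} with label $\beta+\lambda_i$ on $b^{\otimes k}.$ Since $|b|+1$ is even, no signs appear, and we obtain
\[
\sum_{\substack{k_1+k_2 = k\\ \beta_1+\beta_2 = \beta+\lambda_i}}\frac{1}{k_1!\,k_2!}\,\el_{k_1+1,\beta_1}\bigl(\el_{k_2,\beta_2}(b^{\otimes k_2}),b^{\otimes k_1}\bigr) = 0.
\]
The symmetrized operations with labels in $G_0$ of energy less than $E$ vanish. So, by~\ref{it:sep}, only $(\beta_1,\beta_2) = (\beta,\lambda_i)$ and $(\lambda_i,\beta)$ can contribute. In the first case, $\el_{k_2,\lambda_i}(b^{\otimes k_2})$ has degree $0,$ so it is a multiple of $1,$ and the term vanishes by Proposition~\ref{pr:nf}\ref{it:unit}. In the second case, the minimality of $k$ leaves only $k_2 = k.$ Therefore,
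\[
\m_{1,\lambda_i}\bigl(\el_{k,\beta}(b^{\otimes k})\bigr) = 0, \qquad i = 0,\ldots,n.
\]
Since $\lambda_i$ is indecomposable, equation~\eqref{eq:ainf} for $(2,\lambda_i)$ says that $\m_{1,\lambda_i}$ is a derivation of $\Lambda V.$ It is thus contraction with the functional $\m_{1,\lambda_i}|_V.$ By~\ref{it:span}, the common kernel of these contractions is $\Lambda^0V.$ But $\el_{k,\beta}(b^{\otimes k})$ has degree $2-\mu(\beta) \neq 0,$ so it vanishes. Since $\el_{k,\beta}$ is symmetric on $V,$ polarization gives $\el_{k,\beta}|_{V^{\otimes k}} = 0,$ a contradiction.
\end{proof}

\section{Fukaya \texorpdfstring{$A_\infty$}{A-infinity} algebras}\label{sec:Fuk}
\subsection{The construction}\label{ssec:con}
Let $J$ be an $\omega$-tame almost complex structure. For $\beta \in H_2(X,L),$ let $\M_{k+1}(L,\beta)$ be the moduli space of stable $J$-holomorphic disks with $k+1$ cyclically ordered boundary marked points. The classes of such disks generate a monoid $G(J),$ which is discrete by Gromov compactness. Choose obstruction bundle data~\cite{FOII} and, for $(k,\beta)$ in a large finite set, continuous families of perturbations. One obtains operations on differential forms, given by $\m_{1,0} = d$ and otherwise by
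\begin{equation}\label{eq:ops}
\m_{k,\beta}(\alpha_1,\ldots,\alpha_k) = (-1)^{1+\sum_j j(|\alpha_j|+1)}(ev_0)_*\Bigl(\bigwedge_{j=1}^k ev_j^*\alpha_j\Bigr).
\end{equation}
Orientations are as in~\cite[Section 4]{Sol}. We call the result a \textbf{truncated algebra}.

We rely on the following results of Fukaya, Oh, Ohta and Ono. See~\cite{Fu10}, \cite[Section 2]{FOII} and~\cite[Theorem 21.35]{FO20} for the first two, and~\cite[Theorems 4.2.45 and 5.4.2]{FO09} for the third. The versions that retain the labels are written out in~\cite{Yu20,Yu24}.
\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} The forms on $L$ carry an $H_2(X,L)$ labeled $A_\infty$ structure supported in $G(J),$ whose label $0$ part is the de Rham algebra. It is related to every truncated algebra for $J,$ in both directions, by maps supported in $G(J)$ with linear term the identity. These maps satisfy any given one of the equations~\eqref{eq:hom} once the truncation is high enough.
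\item\label{F2} The structures for two tame almost complex structures are related by a homomorphism with linear term the identity.
\item\label{F3} A deformation retraction $(i,p,h)$ of the forms onto $H^*(L)$ transfers the structure to a weakly minimal one on $H^*(L),$ the \textbf{canonical model}. There are homomorphisms in both directions, supported in $G(J),$ with linear terms $i$ and $p.$
\end{enumerate}
The Fukaya $A_\infty$ algebra of $L$ is the algebra over $\Nov$ associated to the structure in~\ref{F1}.

\begin{rem}\label{rem:approx}
Suppose a fixed linear map between spaces of forms intertwines two truncated algebras, for arbitrarily high truncations and suitable choices of data. Composing with the maps of~\ref{F1} and~\ref{F3} gives an approximate homomorphism of canonical models, whose linear term is the induced map on cohomology. The same holds if we first push forward labels, restrict to a face, or pass to the opposite.
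\end{rem}

\begin{lm}\label{lm:def}
If $H^*(L)$ is free, the canonical model can be chosen to be a deformation of $H^*(L).$
\end{lm}
\begin{proof}
Closed representatives of a homogeneous basis of $V$ define an algebra homomorphism $i$ from $\Lambda V$ to the forms. Complete it to a retraction with $h\circ i = 0.$ Products of elements in the image of $i$ are annihilated by $h,$ so the transfer formulas~\cite[Section 6.1]{Sol} give $\m_{k,0} = 0$ for $k \neq 2.$
\end{proof}
We make this choice whenever $H^*(L)$ is free.

\begin{lm}\label{lm:min}
The data can be chosen so that the following holds. Let $\beta \in G(J)$ be indecomposable, and suppose $\M_1(L,\beta)$ consists of regular disks with smooth domain. Then, in the canonical model,
\[
\m_{0,\beta} = \pm\PD\bigl((ev_0)_*[\M_1(L,\beta)]\bigr), \qquad \m_{1,\beta}(b) = \langle b,\partial\beta\rangle\,\m_{0,\beta}, \quad b \in H^1(L).
\]
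\end{lm}
\begin{proof}
The space $\M_1(L,\beta)$ is a closed manifold that represents its virtual class, which gives the first formula. On forms, the second is the divisor equation~\cite[Lemma 13.1]{Fu10}, up to a universal sign that plays no role below. The only further terms in the canonical model are $p\,\m_{2,0}(h\m_{0,\beta},ib)$ and $p\,\m_{2,0}(ib,h\m_{0,\beta}).$ They cancel because both arguments are odd.
\end{proof}

\subsection{Abelian Lagrangians}
Let
\[
\Pi_L = H_2(X,L)\big/\ker\bigl((\omega,\mu,\partial) : H_2(X,L) \to \R\times 2\Z\times H_1(L;\R)\bigr).
\]
\begin{df}
A Lagrangian submanifold $L$ is \textbf{abelian} if its canonical model is abelian after pushing the labels forward to $\Pi_L.$
\end{df}
By Corollary~\ref{cy:nu} and~\ref{F1}--\ref{F3}, this does not depend on any choices.

\begin{pr}\label{pr:formal}
If $L$ is abelian and $H^*(L)$ is free, the Fukaya $A_\infty$ algebra of $L$ is quasi-isomorphic to $H^*(L)\otimes\Nov.$
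\end{pr}
\begin{proof}
Combine~\ref{F3}, Lemma~\ref{lm:def}, and Proposition~\ref{pr:nf} with $E = \infty.$
\end{proof}

The next lemma is Fukaya's trick.
\begin{lm}\label{lm:trick}
Let $\omega,\omega'$ be symplectic forms on $X$ that vanish on $L$ and tame the same $J.$ Let $K \subset H_2(X,L)$ be a subgroup on which $\omega,\omega'$ and $\mu$ vanish. With labels pushed forward to $H_2(X,L)/K,$ the canonical model for $\omega$ is abelian if and only if the one for $\omega'$ is.
\end{lm}
\begin{proof}
The moduli spaces, the Maslov class and formula~\eqref{eq:ops} depend on $J$ and not on the symplectic form. Moreover, $G(J)$ is discrete for both forms. So, we may use the same truncated algebras for both. Apply Remark~\ref{rem:approx} to the identity map, and use Corollary~\ref{cy:nu}.
\end{proof}

\begin{pr}\label{pr:iso}
A Lagrangian submanifold that is Lagrangian isotopic to an abelian one is abelian.
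\end{pr}
\begin{proof}
Write the isotopy as $L_s = \psi_s(L)$ for a smooth isotopy $\psi_s$ of $X,$ and set $\omega_s = \psi_s^*\omega.$ Then $(X,\omega,L_s)$ is isomorphic to $(X,\omega_s,L).$ The class of $\omega_s$ in $H^2(X;\R)$ is constant, so its class in $H^2(X,L;\R)$ varies within a coset of the image of $H^1(L;\R).$ Hence $K = \ker(\omega_s,\mu,\partial)$ is independent of $s.$ For nearby values of $s,$ the forms $\omega_s$ tame a common $J.$ By Lemma~\ref{lm:trick}, whether $L_s$ is abelian is locally constant in $s.$
\end{proof}

\section{Anti-symplectic diffeomorphisms}\label{sec:sym}
The goal of this section is the following.
\begin{tm}\label{tm:sym}
A weakly $\phi$ anti-symmetric Lagrangian submanifold $L$ is abelian.
\end{tm}
In~\cite{Sol}, each step of the obstruction theory is made strictly compatible with the involution. We use $\phi$ only on the first non-zero symmetrized operation, where compatibility up to homotopy suffices.

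The automorphism $\rho = -\phi_*$ of $H_2(X,L)$ preserves $\omega$ and $\mu,$ and satisfies $\partial\rho = g^t\partial,$ where $g^t$ is the transpose of $g|_{H^1(L)}.$ So, it acts on $\Pi_L.$ Let $\m$ be the canonical model with labels in $\Pi_L,$ and set $\m^\rho_{k,\beta} = \m_{k,\rho\beta}.$

\begin{lm}\label{lm:op}
There is an approximate homomorphism $(H^*(L),\m^\rho) \to (H^*(L),\m^{op})$ with linear term $\phi^*.$
\end{lm}
\begin{proof}
The almost complex structure $J' = -\phi_*J$ is $\omega$-tame. Equip $X \sqcup X$ with $J \sqcup J'.$ Mapping the first copy to the second by $\phi,$ and the second to the first by $\phi^{-1},$ gives an anti-symplectic, anti-holomorphic involution. Choose any perturbation data for $L$ in the first copy, and use their image in the second. Solomon's sign formula~\cite[Corollary 5.7]{Sol} gives, for the truncated algebras,
\[
\phi^*\m^{J'}_{k,\rho\beta}(\alpha_1,\ldots,\alpha_k) = (-1)^{\frac{\mu(\beta)}{2}+k+1+s_\tau(\alpha)}\,\m^J_{k,\beta}(\phi^*\alpha_k,\ldots,\phi^*\alpha_1).
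\]
Here we use that $\phi$ preserves the $Pin$ structure. Since $\mu(\beta)/2$ is even, $\phi^*$ intertwines $(\m^{J'})^\rho$ with $(\m^J)^{op}.$ Apply Remark~\ref{rem:approx}, and use~\ref{F2} to replace $J'$ by $J.$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tm:sym}]
Let $\Gamma \subset \C^*$ be the group generated by the eigenvalues of $g,$ and let $\epsilon = (-1)^{\deg}.$ The degree of $\el_{k,\beta}$ has the parity of $k,$ so
\[
\el^{op}_{k,\beta} = (-1)^{k+1}\el_{k,\beta} = -\epsilon\circ\el_{k,\beta}\circ\epsilon^{\otimes k}.
\]
In particular, $\nu(\m^{op}) = \nu(\m) = \nu(\m^\rho).$ Suppose this value is $(E,k) \neq \infty.$ Lemmas~\ref{lm:lead} and~\ref{lm:op} give
\begin{equation}\label{eq:eig}
\el_{k,\rho\beta} = -g^{-1}\circ\el_{k,\beta}\circ g^{\otimes k}, \qquad \omega(\beta) = E.
\end{equation}
So, $\rho$ permutes the finite non-empty set of $\beta\in\Pi_L$ of energy $E$ with $\el_{k,\beta} \neq 0.$ Fix such a $\beta.$ The orbit of $\partial\beta$ under $g^t$ is finite, so $g^t$ has finite order on the span of this orbit. Its eigenvalues there are roots of unity in $\Gamma,$ and these have odd order because $-1 \notin \Gamma.$ Hence $(g^t)^m\partial\beta = \partial\beta$ for some odd $m.$ By the definition of $\Pi_L,$ we have $\rho^m\beta = \beta.$ Iterating~\eqref{eq:eig} gives
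\[
g^{-m}\circ\el_{k,\beta}\circ(g^m)^{\otimes k} = -\el_{k,\beta}.
\]
But all eigenvalues of the operator $\eta \mapsto g^{-m}\circ\eta\circ(g^m)^{\otimes k}$ belong to $\Gamma.$ This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tm:nonfree}]
By Theorem~\ref{tm:sym} and Proposition~\ref{pr:iso}, $L$ is abelian. Bounding cochains and Floer cohomology can be computed in the canonical model~\cite{FO09}, where Lemma~\ref{lm:bc} applies. Non-displaceability follows because Floer cohomology is non-zero and invariant under Hamiltonian isotopy~\cite{FO09}.
\end{proof}

\section{Vanishing tori}\label{sec:van}
Fix a degeneration $f : \X \to \Delta$ and a corner $p.$ At the end of this section we prove the following, and deduce Theorem~\ref{tm:main}.
\begin{tm}\label{tm:van}
A vanishing torus whose minimal Maslov number is not $2$ is abelian.
\end{tm}

\subsection{A K\"ahler form}\label{ssec:kf}
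\begin{lm}\label{lm:kf}
Every K\"ahler form on $\X$ is cohomologous to one that is a constant multiple of the Euclidean form in the coordinates $z_i$ near $p.$
\end{lm}
\begin{proof}
Take a local potential $\varphi.$ After subtracting the real part of a holomorphic polynomial, we have $\varphi(0) = 0$ and $\varphi \geq 2c|z|^2$ on a ball $|z| \leq R_0,$ for some $c > 0.$ The function $c|z|^2+cR_0^2/2$ is larger than $\varphi$ near the center and smaller near the boundary. The regularized maximum of the two~\cite[Lemma I.5.18]{Dem} is strictly plurisubharmonic, and is the required potential.
\end{proof}

Rescaling, we fix a K\"ahler form $\ho$ on $\X$ that is Euclidean on a coordinate ball $B = \{|z| < R\}.$ We call $r$ small if $|r| < R/4.$ Then $\hL_r \subset \X$ and $L_{r,t} \subset X_t$ are Lagrangian for $\ho.$

\begin{rem}\label{rem:exist}
Let $\omega$ be any K\"ahler form on $X_t$ cohomologous to a positive multiple of $\ho|_{X_t}.$ Moser's theorem gives $\psi$ isotopic to the identity with $\psi^*\omega$ equal to that multiple. Thus $\psi(L_{r,t})$ is a vanishing torus.
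\end{rem}

\subsection{Disks in the total space}
Fix a small $r$ and $t$ with $|t| = r_0\cdots r_n.$ Abbreviate $\hL = \hL_r$ and $L = L_{r,t},$ and let $S^1_t = \{s\in\Delta \mid |s| = |t|\}.$ Then $f : \hL \to S^1_t$ is a trivial bundle with fiber $L.$ Give $\hL$ a product orientation and $Pin$ structure extending those of $L.$ Let $j : (X_t,L) \to (\X,\hL)$ denote the inclusion.

On $\X$ we use only the given complex structure. By the maximum principle, all stable disks with boundary on $\hL$ lie in the compact set $\{|f| \leq |t|\}.$ So, their moduli spaces are compact, and~\ref{F1},~\ref{F3} and Lemmas~\ref{lm:def} and~\ref{lm:min} apply to $\hL.$ Let $G \subset H_2(\X,\hL)$ be the monoid generated by these disks. The \textbf{degree} of a class $\beta$ is the winding number of $f$ along $\partial\beta.$ Let $G_0 \subset G$ consist of the elements of degree $0.$ Since $\hL$ is disjoint from the compact divisors $Y_l,$ the intersection numbers $\beta\cdot Y_l$ are defined.

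\begin{lm}\label{lm:deg}
The degree is non-negative on $G,$ so $G_0$ is a face. A stable disk of degree $0$ lies in a single fiber $X_s$ with $s \in S^1_t.$ Each $\beta \in G_0$ belongs to $j_*H_2(X_t,L)$ and satisfies $\beta\cdot Y_l = 0$ for all $l.$ Moreover, $\mu\circ j_* = \mu.$
\end{lm}
\begin{proof}
Let $u$ be a stable disk. On a sphere component, $f\circ u$ is constant. On a disk component, it is a holomorphic function of constant modulus on the boundary. So, its winding number is non-negative, and is zero only if it is constant. Since the domain of $u$ is connected, the first two claims follow. The pairs $(X_s,L_{r,s})$ form a fiber bundle over $S^1_t,$ so their second homology groups have the same image in $H_2(\X,\hL).$ They are also disjoint from $X_0.$ This gives the third claim. The last holds because $df$ trivializes the normal bundle pair of $(X_t,L).$
\end{proof}

Let $\lambda_i$ be the class of the coordinate disks
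\begin{equation}\label{eq:basic}
w \mapsto (z_0,\ldots,wz_i,\ldots,z_n), \qquad |w| \leq 1, \quad z \in \hL.
\end{equation}
It has degree $1,$ Maslov index $2$ and area $\pi r_i^2.$ Since the components $Y_l$ are distinct, $Y_l\cap B = \{z_l = 0\},$ and so
\begin{equation}\label{eq:int}
\lambda_i\cdot Y_l = \delta_{il}.
\end{equation}

\begin{lm}\label{lm:small}
Every element of $G$ of area at most $\pi|r|^2$ has the form $\sum d_l\lambda_l$ with $d_l \geq 0.$ Each $\lambda_i$ is indecomposable, $\M_1(\hL,\lambda_i)$ consists of the regular disks~\eqref{eq:basic}, and $ev_0 : \M_1(\hL,\lambda_i) \to \hL$ is a diffeomorphism.
\end{lm}
\begin{proof}
If a stable disk is not contained in $B,$ a non-constant component passes through a point with $|z| = R/2.$ The ball of radius $R/4$ about that point lies in $B$ and misses $\hL.$ By Lelong's inequality, the disk has area at least $\pi R^2/16 > \pi|r|^2.$ So, stable disks of area at most $\pi|r|^2$ lie in $B \subset \C^{n+1}.$ They have no sphere components, and the $l$-th coordinate of each disk component is $r_l$ times a finite Blaschke product. This proves the first claim. By~\eqref{eq:int}, the coefficients $d_l$ are determined by the class. Hence $\lambda_i$ is indecomposable and is represented only by the disks~\eqref{eq:basic}. These are regular because the linearized operator splits into rank one problems of Maslov index $0$ or $2.$
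\end{proof}

\begin{pr}\label{pr:total}
Suppose the minimal Maslov number of $L \subset X_t$ is not $2.$ Then the restriction to $G_0$ of the canonical model of $\hL$ is abelian.
\end{pr}
\begin{proof}
We check the hypotheses of Theorem~\ref{tm:crit} with $V = H^1(\hL).$ By Lemma~\ref{lm:deg}, $\mu$ does not take the value $2$ on $G_0.$ By Lemmas~\ref{lm:min} and~\ref{lm:small}, we have $\m_{1,\lambda_i}(b) = \pm\langle b,\partial\lambda_i\rangle$ for $b\in V.$ The classes $\partial\lambda_i$ are a basis of $H_1(\hL),$ so condition~\ref{it:span} holds.

Suppose $\beta \in G_0$ and $\beta+\lambda_i = \beta'+\beta''$ with $\beta',\beta''\in G.$ The degrees of $\beta'$ and $\beta''$ add up to $1,$ so we may assume $\beta' \in G_0.$ By Lemma~\ref{lm:deg}, $\beta''\cdot Y_l = \delta_{il}.$ If $\ho(\beta') \geq \ho(\beta),$ then $\ho(\beta'') \leq \pi r_i^2.$ Lemma~\ref{lm:small} and equation~\eqref{eq:int} then give $\beta'' = \lambda_i,$ and so $\beta' = \beta.$ This is condition~\ref{it:sep}.
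\end{proof}

\subsection{Restriction to a fiber}
The degree $0$ disks form a family of moduli spaces over $S^1_t,$ just as the moduli spaces of a pseudoisotopy form a family over an interval. We show that the perturbations can be chosen to respect this.

\begin{pr}\label{pr:res}
Push the labels of the canonical model of $L \subset (X_t,\ho)$ forward to $H_2(\X,\hL).$ The resulting algebra receives an approximate homomorphism with linear term $j^*$ from the restriction to $G_0$ of the canonical model of $\hL.$
\end{pr}
\begin{proof}
By Remark~\ref{rem:approx}, it suffices to choose the data so that the truncated algebras satisfy
\begin{equation}\label{eq:res}
j^*\m^{\hL}_{k,\beta}(\alpha_1,\ldots,\alpha_k) = \sum_{j_*\beta' = \beta}\m^L_{k,\beta'}(j^*\alpha_1,\ldots,j^*\alpha_k), \qquad \beta \in G_0.
\end{equation}
For $\beta = 0,$ this holds because $j^*$ is a map of de Rham algebras.

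\emph{Obstruction spaces.} Call a vector in $\ker df$ vertical. Let $u$ be a stable disk of degree $0,$ lying in $X_s.$ There is an exact sequence of bundle pairs
\begin{equation}\label{eq:ses}
0 \to (u^*TX_s,u^*TL_{r,s}) \to (u^*T\X,u^*T\hL) \overset{df}{\longrightarrow} (\underline\C,\sqrt{-1}s\,\underline\R) \to 0,
\end{equation}
compatible with the linearized Cauchy-Riemann operators. The operator on the quotient is the standard $\bar\partial.$ Since the domain has genus $0,$ this operator is surjective, and its kernel is the line of constants, which evaluates isomorphically to $T_sS^1_t.$ Now take a space of vertical $(0,1)$-forms that makes the problem in $X_s$ transverse and makes $ev_0$ a submersion to $L_{r,s}.$ By~\eqref{eq:ses}, it makes the problem in $\X$ transverse and makes $ev_0$ a submersion to $\hL.$

In the construction of~\cite[Sections 7--8]{FOII}, the obstruction space at a map is a direct sum of finitely many spaces. These are chosen at stable disks close to parts of the map, and are carried to it by parallel transport. All parts of a degree $0$ disk have degree $0.$ By the preceding paragraph, at degree $0$ disks we may choose vertical spaces. The remaining requirements are invariance under automorphisms, effectivity and directness of the sums. They are met by enlarging and perturbing the spaces among vertical forms, exactly as in the construction for $X_s$ itself. We transport with a complex linear connection that preserves $\ker df$ near $f^{-1}(S^1_t).$ Thus, all obstruction spaces in degree $0$ are vertical.

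\emph{Charts.} A Kuranishi chart consists of maps $u'$ such that $\bar\partial u'$ lies in the obstruction space. In degree $0,$ this gives $\bar\partial(f\circ u') = df\circ\bar\partial u' = 0.$ As in Lemma~\ref{lm:deg}, $f\circ u'$ is constant. Hence the maps $f\circ ev_l,$ $l = 0,\ldots,k,$ coincide on every chart, and define a submersion to $S^1_t.$ The obstruction spaces of the maps into $X_t$ form a system of obstruction bundle data for $(X_t,L),$ and the fibers of the charts over $t$ are the associated charts. Thus,
\[
\coprod_{j_*\beta' = \beta}\M_{k+1}(L,\beta') = L \times_{\hL}\M_{k+1}(\hL,\beta)
\]
as spaces with Kuranishi structure, where the fiber product is taken along $ev_0.$ This identification respects all evaluation maps and the decomposition of the boundary. It also respects the orientations of the fibers of $ev_0.$ Indeed, by~\eqref{eq:ses} the two $Pin$ boundary value problems differ by a trivial summand, whose index is the additional factor $T_tS^1_t$ of the target.

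\emph{Perturbations.} Choose continuous families of perturbations for $\hL,$ for which $ev_0$ is a submersion on the perturbed zero sets. Then $f\circ ev_0$ is a submersion there as well. So, the perturbations restrict to the fiber over $t,$ where they are compatible at the boundary and make $ev_0$ a submersion to $L.$ Use these restrictions to define $\m^L.$ Equation~\eqref{eq:res} now follows from~\eqref{eq:ops} and base change for integration along the fiber.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tm:van}]
Pulling back by $\psi,$ we may assume the torus is $L = L_{r,t}$ and $\omega$ tames the complex structure. The class of $\omega$ still extends to $\X.$ Let
\[
K = \ker\bigl(j_* : H_2(X_t,L) \to H_2(\X,\hL)\bigr).
\]
The map $j^* : H^*(\hL) \to H^*(L)$ is surjective. So, by Propositions~\ref{pr:total} and~\ref{pr:res} and Corollary~\ref{cy:nu}, the canonical model of $L$ for $\ho$ is abelian with labels in $H_2(X_t,L)/K.$

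Clearly $\ho$ and $\mu$ vanish on $K.$ We claim that $\partial$ and $\omega$ do too. Let $\beta \in K.$ Since $H_1(L) \to H_1(\hL)$ is injective, $\partial\beta = 0,$ and $\beta$ lifts to a class $a \in H_2(X_t).$ The image of $a$ in $H_2(\X)$ comes from $H_2(\hL),$ so it is zero because $\hL$ lies in a ball. Since $[\omega]$ extends to $\X,$ we obtain $\omega(\beta) = 0.$

By Lemma~\ref{lm:trick}, the canonical model for $\omega$ is abelian with labels in $H_2(X_t,L)/K.$ By the claim, $\Pi_L$ is a quotient of this group. So, $L$ is abelian.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tm:main}]
By Theorem~\ref{tm:sym} or Theorem~\ref{tm:van}, together with Proposition~\ref{pr:iso}, $L$ is abelian. Apply Proposition~\ref{pr:formal}.
\end{proof}

\section{Obstructed special Lagrangian tori}\label{sec:counter}
We put a real structure on one of Schoen's fiber products~\cite{Sch} so that the real locus is a torus. Holomorphic disks then double to rational curves, and the smallest ones can be listed.

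\subsection{The threefold}
Let $\pi : S \to \C P^1$ be the rational elliptic surface obtained from a general pencil of plane cubics. Its fibers are irreducible. Let $F = -K_S$ be the fiber class, and let $\Sigma$ be an exceptional curve, so that $\Sigma$ is a section with $\Sigma^2 = -1.$ Choose the coordinate on $\C P^1$ so that all critical values of $\pi$ lie in the open upper half plane. Let $\overline S$ denote $S$ with the conjugate complex structure, and set
\[
X = \{(x,y) \in S\times\overline S \mid \pi(x) = \overline{\pi(y)}\}.
\]
The critical values of $\pi$ and $\bar\pi$ are disjoint, so $X$ is smooth. It is an anticanonical divisor, so $K_X$ is trivial, and it is simply connected~\cite{Sch}. The map $\phi(x,y) = (y,x)$ is an anti-holomorphic involution of $X.$ Its fixed locus is $L \simeq \pi^{-1}(\R P^1).$ Since $\pi$ is a trivial smooth torus bundle over the closed lower half plane, $L$ is a $3$-torus.

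The class $H = 4F+3\Sigma$ satisfies $H^2 = 15,$ $H\cdot\Sigma = 1$ and $H\cdot F = 3.$ It has degree at least $4$ on every irreducible curve other than $\Sigma$ and the fibers. So, it is ample. Let $\omega_S$ be a K\"ahler form in this class, and let $\omega$ be the Ricci-flat K\"ahler form on $X$ cohomologous to the restriction of $\omega_S\oplus(-\omega_S).$ By uniqueness, $\phi^*\omega = -\omega.$ A suitable holomorphic volume form satisfies $\phi^*\Omega = \overline\Omega.$ Hence $L$ is special Lagrangian, and its Maslov class vanishes.

Let $C = X\cap(\Sigma\times\overline\Sigma).$ This is a $\phi$ invariant section of $X \to \C P^1$ of area $2,$ with normal bundle $\mathcal O(-1)\oplus\mathcal O(-1).$ The circle $\gamma = C\cap L$ projects diffeomorphically to $\R P^1,$ so $[\gamma] \neq 0$ in $H_1(L;\R).$ It cuts $C$ into two disks of area $1.$ Denote their classes by $\beta_\pm,$ with $\partial\beta_\pm = \pm[\gamma].$

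\begin{lm}\label{lm:two}
The two halves of $C$ are regular. They are the only non-constant stable disks with boundary on $L$ and area less than $3/2.$
\end{lm}
\begin{proof}
The area of an irreducible curve in $X$ is the sum of the $H$ degrees of its two projections. If the curve lies in a fiber, one projection covers a fiber of $\pi,$ and the area is at least $3.$ Otherwise, both projections are horizontal, and the area is at least $3$ unless both have image $\Sigma.$ So, $C$ is the only irreducible curve of area less than $3.$ In particular, sphere bubbles have area at least $2.$ By Schwarz reflection, a non-constant disk of area less than $3/2$ doubles to a sphere of area less than $3,$ which must map isomorphically onto $C.$ Regularity follows by doubling from $H^1(C,TX|_C) = 0.$
\end{proof}

\subsection{The obstruction}
\begin{proof}[Proof of Theorem~\ref{tm:counter}]
First let $n = 3.$ By Lemma~\ref{lm:two}, the classes $\beta_\pm$ are indecomposable, and $ev_0$ identifies $\M_1(L,\beta_\pm)$ with $\gamma.$ Let $\zeta = \PD[\gamma] \neq 0.$ By Lemma~\ref{lm:min}, there are signs $\epsilon_\pm$ such that $\m_{0,\beta_\pm} = \epsilon_\pm\zeta.$ Push the labels forward to $\R$ by $\omega.$ At energy $1,$ the same lemma gives
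\[
\el_{0,1} = (\epsilon_++\epsilon_-)\zeta, \qquad \el_{1,1}(b) = (\epsilon_+-\epsilon_-)\langle b,\gamma\rangle\zeta, \quad b \in H^1(L).
\]
These cannot both vanish, so the canonical model is not abelian with labels in $\R.$ Gapped quasi-isomorphisms have homotopy inverses~\cite[Theorem 4.2.45]{FO09}. So, if the Fukaya $A_\infty$ algebra were quasi-isomorphic to $H^*(L)\otimes\Nov,$ there would be a homomorphism with invertible linear term from the canonical model to an abelian algebra. This contradicts Corollary~\ref{cy:nu}, and proves~\ref{it:nf}.

By McLean's theorem~\cite{McL}, $L$ belongs to a smooth family of special Lagrangian tori $L_v,$ parameterized by their flux $v$ in a neighborhood of $0 \in H^1(L;\R).$ Write $L_v = \psi_v(L)$ for a smooth family of diffeomorphisms with $\psi_0 = \Id,$ and set $\omega_v = \psi_v^*\omega.$ For small $v,$ the complex structure $J$ satisfies
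\[
\tfrac{9}{10}\,\omega(\xi,J\xi) \leq \omega_v(\xi,J\xi) \leq \tfrac{11}{10}\,\omega(\xi,J\xi).
\]
So, we may compute the algebra of $(X,\omega,L_v) \simeq (X,\omega_v,L)$ using $J.$ For a suitable sign convention for flux, $\omega_v(\beta_\pm) = 1\pm\langle v,\gamma\rangle.$ All other non-zero elements of $G(J)$ have $\omega_v$ area at least $27/20.$ Suppose $\langle v,\gamma\rangle \neq 0.$ Then exactly one non-zero class has the least area $E = 1-|\langle v,\gamma\rangle|.$ For any $b \in H^1(L)\otimes\Nov_+,$ the label $0$ operations vanish on powers of $b,$ and therefore
\[
\sum_{k,\beta}T^{\omega_v(\beta)}\m_{k,\beta}(b^{\otimes k}) = \pm T^E\zeta + (\text{higher powers of } T) \neq 0.
\]
This proves~\ref{it:ob}.

For $n > 3,$ multiply $(X,L,\phi)$ by $n-3$ copies of the elliptic curve $\C/\Z[\sqrt{-1}],$ the circle $\R/\Z$ and complex conjugation. Stable disks are constant in the new factors, and the halves of $C$ remain regular. The same argument applies with $\zeta = \PD[\gamma\times(\R/\Z)^{n-3}].$
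\end{proof}

\appendix
\section{SYZ fibers are vanishing tori}\label{sec:syz}
Near $L_{r,t},$ use the coordinates on $X_t$ given by
\[
\log(z_l/r_l) = x_l+\sqrt{-1}\theta_l, \qquad l = 1,\ldots,n.
\]
Thus $L_{r,t} = \{x = 0\}.$ For $|r|$ sufficiently small, the tube $U = \{|x| < 1\}$ lies in the coordinate chart of the corner. Give it the flat metric $\sum(dx_l^2+d\theta_l^2).$

\begin{lm}\label{lm:graph}
For each $M \geq 1$ there is $\eta > 0,$ depending only on $M$ and $n,$ with the following property. Let $\omega$ be a K\"ahler form on $X_t$ whose class extends to $\X.$ Suppose a constant multiple of its metric lies between $M^{-1}$ and $M$ times the flat metric on $U.$ Then a Lagrangian graph $\{x = a(\theta)\}$ with $\|a\|_{C^1} < \eta$ is a vanishing torus.
\end{lm}
\begin{proof}
Fix a compactly supported function $\chi$ on the unit ball with $\chi(0) = 1.$ Set $\psi(x,\theta) = (x+\chi(x)a(\theta),\theta)$ on $U,$ and extend by the identity. For small $\eta,$ this is a diffeomorphism isotopic to the identity that carries $L_{r,t}$ to the graph. The complex structure $J$ is constant in our coordinates, and $|d\psi-\Id| = O(\eta).$ So, after rescaling $\omega,$ on $U$ we have
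\[
\psi^*\omega(\xi,J\xi) = \omega(d\psi\,\xi,J\,d\psi\,\xi)+\omega(d\psi\,\xi,[d\psi,J]\xi) \geq \bigl(M^{-1}-O(M\eta)\bigr)|\xi|^2.
\]
Hence $\psi^*\omega$ tames $J$ when $\eta$ is small.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cy:syz}]
After a finite base change, which does not alter the smooth fibers, the degeneration has a projective semistable model $\X.$ The total space is K\"ahler over a smaller disk. It is smooth, so the polarization extends to it, and hence so does the class of the Calabi-Yau form. The $n$ dimensional faces of the essential skeleton correspond to zero dimensional strata of $X_0,$ and these are corners.

We recall what the construction of the SYZ fibers provides~\cite[Section 4]{Li23}, \cite[Section 2]{Li26}; the hypothesis of~\cite{Li26} is proved in~\cite{BL}. Given $\delta,$ one fixes a compact subset of the open $n$ dimensional faces on which the limiting real Monge-Amp\`ere potential is smooth with positive definite Hessian. One considers the tori $L_{r,t}$ for which $(\log r_i/\log|t|)_i$ lies in this subset. In particular, $|r| \to 0$ uniformly as $t \to 0.$ On the tubes around these tori, the rescaled Calabi-Yau structure converges smoothly and uniformly to the flat structure determined by the Hessian. The SYZ fibers are obtained from the tori $L_{r,t}$ by the implicit function theorem, and are graphs over them whose $C^1$ norm tends to zero.

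Thus, for small $t,$ Lemma~\ref{lm:graph} applies to all SYZ fibers with a single constant $M.$ They are special Lagrangian, so their Maslov class vanishes. Apply Theorem~\ref{tm:main}\ref{it:van}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Aur} D. Auroux, \emph{Holomorphic discs of negative Maslov index and extended deformations in mirror symmetry}, arXiv:2309.13010.
\bibitem{BH} S. Bai and S. Haney, \emph{On intrinsic homological mirror symmetry for toric degenerations}, arXiv:2609.21720.
\bibitem{BL} H. Blum and Y. Liu, \emph{Valuative independence for Calabi--Yau varieties}, arXiv:2604.27890.
\bibitem{Dem} J.-P. Demailly, \emph{Complex analytic and differential geometry}, online book, 2012.
\bibitem{Fu06} K. Fukaya, \emph{Application of Floer homology of Lagrangian submanifolds to symplectic topology}, in Morse theoretic methods in nonlinear analysis and in symplectic topology, Springer, 2006, 231--276.
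\bibitem{Fu10} K. Fukaya, \emph{Cyclic symmetry and adic convergence in Lagrangian Floer theory}, Kyoto J. Math. \textbf{50} (2010), 521--590.
\bibitem{FO09} K. Fukaya, Y.-G. Oh, H. Ohta and K. Ono, \emph{Lagrangian intersection Floer theory: anomaly and obstruction}, AMS/IP Stud. Adv. Math. \textbf{46}, 2009.
\bibitem{FO17} K. Fukaya, Y.-G. Oh, H. Ohta and K. Ono, \emph{Antisymplectic involution and Floer cohomology}, Geom. Topol. \textbf{21} (2017), 1--106.
\bibitem{FO20} K. Fukaya, Y.-G. Oh, H. Ohta and K. Ono, \emph{Kuranishi structures and virtual fundamental chains}, Springer Monographs in Mathematics, 2020.
\bibitem{FOII} K. Fukaya, Y.-G. Oh, H. Ohta and K. Ono, \emph{Construction of Kuranishi structures on the moduli spaces of pseudo-holomorphic disks: II}, arXiv:1808.06106.
\bibitem{GI} E. Gonz\'alez and H. Iritani, \emph{Seidel elements and potential functions of holomorphic disc counting}, arXiv:1301.5454.
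\bibitem{Li23} Y. Li, \emph{Metric SYZ conjecture and non-Archimedean geometry}, Duke Math. J. \textbf{172} (2023); arXiv:2007.01384.
\bibitem{Li26} Y. Li, \emph{Valuative independence and metric SYZ conjecture}, arXiv:2605.00516.
\bibitem{McL} R. C. McLean, \emph{Deformations of calibrated submanifolds}, Comm. Anal. Geom. \textbf{6} (1998), 705--747.
\bibitem{Sch} C. Schoen, \emph{On fiber products of rational elliptic surfaces with section}, Math. Z. \textbf{197} (1988), 177--199.
\bibitem{STV} E. Shelukhin, D. Tonkonog and R. Vianna, \emph{Geometry of symplectic flux and Lagrangian torus fibrations}, arXiv:1804.02044.
\bibitem{Sol} J. P. Solomon, \emph{Involutions, obstructions and mirror symmetry}, Adv. Math. \textbf{367} (2020), 107107; arXiv:1810.07027.
\bibitem{SYZ} A. Strominger, S.-T. Yau and E. Zaslow, \emph{Mirror symmetry is $T$-duality}, Nuclear Phys. B \textbf{479} (1996), 243--259.
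\bibitem{Yu20} H. Yuan, \emph{Family Floer program and non-archimedean SYZ mirror construction}, arXiv:2003.06106.
\bibitem{Yu24} H. Yuan, \emph{Non-archimedean analytic continuation of unobstructedness}, arXiv:2401.02577.
\end{thebibliography}
\end{document}
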